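# Subcritical Turing bifurcation and a proof of the onset of homoclinic snaking

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a super/subcritical transition of a Turing bifurcation with a restabilising quintic term creates two unbounded branches of localised patterns in any analytic two-component reaction–diffusion system. The exponentially small width of their pinning region is obtained rigorously in terms of one Stokes constant. This constant is shown to be non-zero for generic kinetics, for an explicit model with source and loss, and for the cubic–quintic Swift–Hohenberg equation. In the generalised Schnakenberg system, the required transition is shown to exist for all positive source and loss rates.

## I. Introduction

The instability discovered by Turing [1] produces patterns that fill the whole domain. Yet many chemical and biological patterns occupy only a patch of it. The usual explanation is that fronts between a pattern and a uniform background become pinned [2]. Patches of every length then lie on two branches that fold back and forth across a pinning interval, a scenario known as homoclinic snaking [3].

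Breña-Medina and Champneys [4] linked the two mechanisms. They argued that source and loss terms make a Turing bifurcation change from supercritical to subcritical, and that snaking generically emerges from this degenerate point. Their evidence was a normal-form argument and numerical continuation for a generalised Schnakenberg system.

A normal form cannot settle the matter. It is integrable at every order, and its pinning interval has zero length. Snaking depends on an exponentially small remainder, which must be both estimated and shown not to vanish.

Here we carry out both steps, without variational structure or computer assistance. Theorem 1 gives the branches and the width of the pinning interval. Theorem 2 shows that the width is positive in explicit models and generically. Theorem 3 verifies the hypotheses of Theorem 1 for the model of Ref. [4].

The closest earlier work is of three kinds. Width formulas were derived by formal exponential asymptotics for Swift–Hohenberg equations [5,6], for a Schnakenberg system [7] and, by Villar-Sepúlveda, for general systems [8]; the constants in them were evaluated numerically. Beck *et al.* [9] and Sandstede [10] proved that a suitable loop of fronts forces snaking, and van den Berg, Duchesne and Lessard [11] verified such loops by computer in particular Swift–Hohenberg and Gray–Scott problems. Villar-Sepúlveda and Champneys [12] located degenerate Turing points in the Brusselator and, for small diffusion ratio, in Schnakenberg-type models. To our knowledge, neither the width formula nor the opening of the pinning region at a degenerate point has been proved before.

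Our method adapts Lazutkin's complex continuation of separatrices [13], with estimates on the imaginary axis as in Ref. [14]. Related work treats homoclinic orbits at non-degenerate Hamiltonian–Hopf points of Hamiltonian systems [15,16]. The idea of proving that a Stokes constant is non-zero from the sign of a Borel transform is taken from the study of maps [17].

## II. Local analysis

We study

$$U_t=D_1U_{xx}+F(U,V),\qquad V_t=D_2V_{xx}+G(U,V),\qquad x\in\mathbb R. \tag{1}$$

The data are real analytic in $(U,V)$ and in two parameters. Write $u=U-U_0$ and $v=V-V_0$ for the deviation from a homogeneous state.

Steady states solve a reversible system in $\mathbb R^4$. At a Turing point its linearisation has double non-semisimple eigenvalues $\pm ik_c$, and we scale $x$ so that $k_c=1$. For any $N$, a polynomial change of variables, analytic in the parameters, gives the normal form [18]

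$$A'=i\Omega A+B+R_1,\qquad B'=i\Omega B+QA+R_2. \tag{2}$$

The reverser is $(A,B)\mapsto(\bar A,-\bar B)$, and $R_1,R_2$ vanish to order $2N+1$. The functions $\Omega$ and $Q$ are real polynomials in $\rho=|A|^2$ and $K=\operatorname{Im}(\bar AB)$.

We call the Turing point an *admissible degenerate point* if there are coordinates $(\mu,\nu)$ in the parameter plane, centred there, such that $\mu=Q(0,0)$ and

$$Q=\mu-\nu\rho+q\rho^2+q_KK+\cdots,\qquad q>0. \tag{3}$$

The omitted terms have degree at least three when $\nu,\rho$ count once and $\mu,K$ count twice. The bifurcation at $\mu=0$ is subcritical for $\nu>0$.

To compute $q$, set $\mu=\nu=0$, $\Omega=1+\omega_1\rho+\cdots$ and $A=\mathcal Ae^{ix}$. Give $\mathcal A$ weight one and $d/dx$ weight two. Eliminating $B$ yields, up to weight five,

$$\mathcal A''+i\alpha_1|\mathcal A|^2\mathcal A'+i\alpha_2\mathcal A^2\bar{\mathcal A}'+\alpha_3|\mathcal A|^4\mathcal A=0, \tag{4}$$

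where $\alpha_1=q_K/2-3\omega_1$, $\alpha_2=-q_K/2-\omega_1$ and $\alpha_3=q_K\omega_1-\omega_1^2-q$. Hence, as in Ref. [8],

$$q=-\alpha_3-\tfrac1{16}(\alpha_1+\alpha_2)(3\alpha_1-5\alpha_2). \tag{5}$$

When $F_V\ne0$ we may take $u=A+\bar A$ at linear order. The first harmonic of $u$ then differs from $\mathcal A$ only at weight three and also obeys (4). The $\alpha_i$ can therefore be found by harmonic balance.

In this section we rescale $(A,B)$ so that $q=3$. We put $n=1$ in general. If $F$ and $G$ are odd in $(u,v)$, we may instead put $n=2$.

**Theorem 1.** *At an admissible degenerate point there is a constant $S\in\mathbb C$ such that the following hold for all small $\nu>0$.*

*(i) There is a loop of stationary fronts, indexed by $\varphi\in\mathbb R/2\pi\mathbb Z$, joining the homogeneous state to periodic patterns. They occur at*

$$\mu(\varphi)=\mu_0+\frac1\varepsilon\,e^{-n\pi k/(2\varepsilon)}\left[\operatorname{Re}\big(Se^{in\varphi}\big)+o(1)\right]. \tag{6}$$

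*Here $\mu_0=\nu^2/16+O(\nu^3)$, and $\pm\varepsilon\pm ik$ are the spatial eigenvalues at $\mu_0$. The error and each of its $\varphi$-derivatives tend to zero uniformly as $\nu\to0$.*

*(ii) There are two smooth unbounded branches of even localised states. Along each, $|\varphi|$ and the number of peaks tend to infinity, and $\mu-\mu(\varphi)\to0$.*

*(iii) If $S\ne0$, each branch has infinitely many folds. Localised states with arbitrarily many peaks coexist for every $\mu$ in an open interval of length $(2|S|+o(1))\,\varepsilon^{-1}e^{-n\pi k/(2\varepsilon)}$.*

The rest of this section is the proof. We write $\lesssim$ for bounds that are uniform as $\nu\to0$.

### The front of the truncated system

Put $A=\sqrt\rho\,e^{i\theta}$, $B=(y+i\kappa)A$ and $Z=(\rho,y,\kappa)$. Since $\theta'=\Omega+\kappa+O(\rho^N)$, we can use $\theta$ as time:

$$\frac{dZ}{d\theta}=f(Z)+\rho^Nf_1(\sqrt\rho,y,\kappa,\theta),\qquad f=\frac{(2\rho y,\;Q-y^2+\kappa^2,\;-2y\kappa)}{\Omega+\kappa}. \tag{7}$$

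The function $f_1$ is $2\pi/n$-periodic in $\theta$. It is holomorphic and bounded for $|\operatorname{Im}\theta|\le2$ and small values of its other arguments. The truncated system, with $f_1=0$, conserves

$$K=\rho\kappa,\qquad H=\rho(y^2+\kappa^2)-\int_0^\rho Q(\rho',K)\,d\rho'.$$

On $H=K=0$ we have $y^2=\mu-\nu\rho/2+\rho^2+\cdots$. This has a double zero $\rho_*=\nu/4+O(\nu^2)$ at the Maxwell value $\mu_M=\nu^2/16+O(\nu^3)$. There it gives a front $Z_0(s)$ on which $y=y_0(\rho)=(\rho_*-\rho)\gamma(\rho)$, with $\gamma$ analytic and close to one.

Until the end of the proof, $\varepsilon=\sqrt{\mu_M}$ and $k=\Omega(0,0)$ are evaluated at $\mu_M$, and $T=\pi k/(2\varepsilon)$. The front satisfies $ds/d\rho=\chi(\rho)/[\rho(\rho_*-\rho)]$, where $\chi=\Omega/(2\gamma)$ and $\chi(0)=\rho_*T/\pi$. Partial fractions give

$$s=t-\chi_1\log(\rho_*-\rho)+J(\rho),\qquad \rho=\frac{\rho_*}{1+e^{-\pi t/T}}. \tag{8}$$

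Here $\chi_1=[\chi(\rho_*)-\chi(0)]/\rho_*$ and $J$ are analytic up to $\nu=0$, and $J(0)=0$.

Consider the rectangle $|\operatorname{Re}s|\le T$, $0\le\operatorname{Im}s\le T-d$, and put $\langle s\rangle=|\operatorname{Re}s|+T-\operatorname{Im}s$. On the disc $|t-s|\le\langle s\rangle/4$, both $|\rho|$ and $|\rho_*-\rho|$ are comparable with $1/\langle s\rangle$. The terms added to $t$ in (8) are thus $O(\log\langle s\rangle)$, with $t$-derivative $O(1/\langle s\rangle)$. For large $d$ we can solve for $t$ by contraction. So $Z_0$ extends holomorphically to the rectangle, and

$$|\rho_0|\asymp|y_0|\asymp\frac1{\langle s\rangle},\qquad \varepsilon\lesssim\frac1{\langle s\rangle},\qquad |Df(Z)|\le\frac{c_0}{\langle s\rangle}\ \text{ if }\ |Z-Z_0|\le\frac{|\rho_0|}2. \tag{9}$$

By (3) and (7), $c_0\ge1$ can be chosen to depend only on $q_K$, and not on $N$. We fix $N\ge4c_0+3$, then take $d$ large and finally $\nu$ small.

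As $\nu\to0$, $Z_0(iT+z)$ converges for $\operatorname{Im}z\le-d$. The limit, also written $Z_0$, is given by

$$z=\frac1{2\rho}-\chi_1\log(-\rho)+J(\rho). \tag{10}$$

### A loop of fronts

Scale $Z$ by $\varepsilon$, use the slow time $X=\varepsilon s$, and put $\mu=\mu_M+\varepsilon^2\tilde\mu$ and $K=\varepsilon^2\tilde K$. The remainder in (7) becomes $O(\varepsilon^{N-2})$. The truncated field tends to

$$(2\rho y,\;1+\tilde\mu-4\rho+3\rho^2+q_K\rho\kappa-y^2+\kappa^2,\;-2y\kappa).$$

The limiting front is $\rho=1-y=(1+e^{-2X})^{-1}$. It leaves $(0,1,0)$, whose exponents in the variables $(\sqrt\rho,y,\kappa)$ are $1,-2,-2$. This equilibrium persists in the full system, and its unstable manifold is that of the homogeneous state. The front arrives at $(1,0,0)$, whose exponents are $-2,0,2$.

By reversibility, a solution with $y=0$ at $\theta=0$ and $\theta=\pi/n$ is symmetric and periodic. Given the first condition, the second, divided by $\varepsilon$, reads

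$$1+\tilde\mu-4\rho+3\rho^2+q_K\tilde K+\tilde K^2/\rho^2=O(\varepsilon).$$

This determines the initial value of $\rho$ near $1$. We obtain symmetric periodic orbits, indexed by $(\tilde\mu,\tilde K)$ and $O(\varepsilon^{N-2})$-close to the truncated equilibria. Their non-trivial Floquet multipliers are positive and hyperbolic.

On fixed complex neighbourhoods of the two end points, the flow map over $\theta$-length $2\pi\lfloor1/\varepsilon\rfloor$ is $O(\varepsilon^{N-2})$-close to the truncated one. It has one expanding multiplier at the first point and one contracting multiplier at the second, both bounded away from the unit circle. The corresponding invariant curves have linearising parametrisations, which are unique up to scaling and depend analytically on the map [19]. By uniqueness they also linearise the map over one period.

Carry these curves along the flow and write the linear coordinate as an exponential of $s$. This gives parametrisations $Z^-(s,\theta)$ of the unstable manifold and $Z^+(s,\theta)$ of the stable manifold. They are holomorphic, real for real arguments, $2\pi/n$-periodic in $\theta$, and satisfy

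$$(\partial_s+\partial_\theta)Z=f+\rho^Nf_1. \tag{11}$$

We normalise them so that their truncated counterparts equal $Z_0$ when $\tilde\mu=\tilde K=0$. In scaled variables, $Z^\pm$ differs from its counterpart by $O(\varepsilon^{N-2})$ near $X=0$ and on the side $\operatorname{Re}s=\pm T$ of the rectangle. Indeed, these sets are reached in bounded slow time along paths that avoid the poles $X=\pm i\pi/2$.

A front is a solution $P=(\tilde\mu,\tilde K,X_1)$ of

$$Z^-(0,\varphi)-Z^+(X_1/\varepsilon,\varphi)=0. \tag{12}$$

In the limiting system, use $(H,K,\rho)$ as coordinates near the midpoint of the front. On $Z^-$ we have $H=K=0$. On $Z^+$ we have $K=\tilde K$, and $H$ takes its value at the equilibrium. That point is critical for $H$ at fixed $K$, so the $\tilde\mu$-derivative of this value is $-\rho=-1$. The limiting Jacobian of (12) is therefore

$$\mathcal J=\begin{pmatrix}1&*&0\\0&-1&0\\ *&*&-1/2\end{pmatrix}. \tag{13}$$

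It is invertible. Hence (12) has a unique small solution $P(\varphi)=O(\varepsilon^{N-2})$, which is periodic, holomorphic for $|\operatorname{Im}\varphi|\le1$ and real for real $\varphi$.

We now use Theorem 1 of Ref. [10]. It concerns a smooth reversible system in $\mathbb R^4$ with a regular $C^1$ loop of fronts between a hyperbolic equilibrium and symmetric periodic orbits with positive hyperbolic multipliers. Each front must be a transverse intersection, in the phase space extended by $\mu$, of the invariant manifolds of the equilibrium and of the family of periodic orbits. If the asymptotic phase has non-zero winding number around the loop, the theorem gives two smooth unbounded branches of symmetric localised states. Along them the plateau length tends to infinity, and $\mu$ approaches its value on the repeatedly traversed loop exponentially fast.

Transversality follows here from (13). The front with index $\varphi$ reaches a fixed small distance from its periodic orbit at a value of $\theta$ equal to $\varphi$ plus a periodic function of $\varphi$. The winding number is thus $\pm1$, which proves (ii).

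### Continuation towards the singularity

Fix $P=P(0)$ and absorb the shift $X_1$ into $Z^+$. Continue each $Z^\pm$ horizontally by (11), from $\operatorname{Re}s=\pm T$ to $\operatorname{Re}s=\mp2$. In unscaled variables, $E=Z^\pm-Z_0$ starts at size $O(\varepsilon^{N-1})$. Since $\mu-\mu_M=O(\varepsilon^N)$, (9) gives

$$|E'|\le c_0\langle s\rangle^{-1}|E|+O(\langle s\rangle^{-N})$$

as long as $|E|\le|\rho_0|/2$. The weight $\langle s\rangle$ decreases at unit speed up to the imaginary axis, and $N-1>c_0$. Gronwall's inequality yields

$$|Z^\pm-Z_0|\lesssim\langle s\rangle^{1-N},\qquad|\operatorname{Im}\theta|\le2. \tag{14}$$

The constant is independent of $d$, so the condition on $E$ holds throughout when $d$ is large.

At $\mu=\nu=0$, apply the same estimate to solutions started from $Z_0$ on $\operatorname{Re}z=\pm L$. Two solutions that obey (14) out to distance $L$ differ by $O(L^{1-N+c_0})$ at a fixed point. Letting $L\to\infty$ gives unique *inner solutions* $Z^\pm(z,\theta)$ obeying (14) on $\pm\operatorname{Re}z\ge-2$, $\operatorname{Im}z\le-d$. By Montel's theorem and uniqueness, they are the limits of $Z^\pm(iT+z,\theta)$ as $\nu\to0$.

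This construction of the inner solutions does not use reality. It applies to complex coefficients and depends holomorphically on them.

### The splitting

Let $\mathcal D=Z^--Z^+$ on the segment $s=iT-i\sigma$, $d\le\sigma\le T$. Let $\Phi(\sigma)$ be the fundamental matrix of the truncated system linearised along $Z_0$, with $\Phi(d)=I$. By (9), $|\Phi^{\pm1}|\le\sigma^{c_0}$.

We need a sharper bound. Along a solution $\delta Z=\Phi C$, the quantities

$$\delta K=\rho\,\delta\kappa,\qquad \delta H=2\rho y\,\big(\delta y-y_0'(\rho)\delta\rho\big)+O(\rho)\,\delta K$$

are constant. With $\dot\rho_0=2\rho y/\Omega$, the first component of the linearised equation is

$$\frac d{ds}\frac{\delta\rho}{\dot\rho_0}=\frac{\delta y-y_0'(\rho)\delta\rho}{y}+O(\delta\kappa).$$

Using (9) and integrating once, we find, for fixed $d$,

$$|\Phi(\sigma)C|\lesssim\sigma^2|\delta H|+\sigma|C|. \tag{15}$$

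For functions of $\theta$ use the Banach algebra norm $\|Y\|=\sum_{l\in n\mathbb Z}e^{|l|}|Y_l|$ on Fourier coefficients. By (11) and (14), $Y=\Phi^{-1}\mathcal D$ satisfies

$$\frac{dY_l}{d\sigma}+lY_l=(MY)_l,\qquad \|M\|\lesssim\sigma^{1-N+2c_0}\le\sigma^{-2-2c_0}, \tag{16}$$

with a constant independent of $d$. Write $Y_+$ for the modes $l\ge n$ and $Y_-$ for the modes $l\le0$.

Take the inner solutions first. There $Y\to0$ as $\sigma\to\infty$, so

$$\begin{aligned}Y_l(\sigma)&=e^{-l(\sigma-d)}Y_l(d)+\int_d^\sigma e^{-l(\sigma-\tau)}(MY)_l\,d\tau,&&l\ge n,\\ Y_l(\sigma)&=-\int_\sigma^\infty e^{-l(\sigma-\tau)}(MY)_l\,d\tau,&&l\le0.\end{aligned} \tag{17}$$

For large $d$ this is a contraction both in $\sup\|Y\|$ and in $\sup e^{n\sigma}\|Y\|$. Hence $\|Y\|\lesssim e^{-n\sigma}$. Substituting back gives a vector $C$ with

$$Y=e^{-n\sigma}\big(Ce^{in\theta}+O(\sigma^{-1-2c_0})\big). \tag{18}$$

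We define the Stokes constant by

$$S=-2\,dH(Z_0)\,\Phi C=-2\lim_{\sigma\to\infty}e^{n\sigma}\big[H(Z^-)-H(Z^+)\big]_n. \tag{19}$$

It is independent of $d$. As a locally uniform limit, it is holomorphic in the coefficients of the system. By (15) and (18), the inner solutions satisfy

$$S=0\quad\Longrightarrow\quad\|\mathcal D\|\lesssim\sigma e^{-n\sigma}. \tag{20}$$

Now let $\nu>0$. At $\sigma=T$, $\mathcal D$ is real for real $\theta$ and vanishes at $\theta=0$. Thus, for real $\theta$,

$$\mathcal D(T,\theta)=2\operatorname{Re}\big[\mathcal D_+(T,\theta)-\mathcal D_+(T,0)\big], \tag{21}$$

and so $\|Y_-(T)\|\le3T^{2c_0}\|Y_+(T)\|$. Put

$$a_+=\sup e^{n\sigma}\|Y_+\|,\qquad a_-=\sup\sigma^{-2c_0}e^{n\sigma}\|Y_-\|.$$

Integrate $Y_+$ forwards from $d$ and $Y_-$ backwards from $T$. Since $\sigma^{2c_0}e^{-n\sigma}$ decreases for $\sigma\ge d$,

$$a_+\le e^{nd}\|Y(d)\|+O(d^{-1})(a_++a_-),\qquad a_-\le3a_++O(d^{-1})(a_++a_-).$$

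So $a_\pm$ are bounded uniformly in $\nu$, and $\|MY\|\lesssim\sigma^{-2}e^{-n\sigma}$.

It follows that the modes $l>n$ contribute $O(T^{-2}e^{-nT})$ at $\sigma=T$. It also follows that $e^{nT}Y_n(T)=e^{n\sigma}Y_n(\sigma)+O(1/\sigma)$. Letting $\nu\to0$ at fixed $\sigma$, and then $\sigma\to\infty$, we obtain

$$Y_+(T)=e^{-nT}\big(Ce^{in\theta}+o(1)\big).$$

Together with (15), (19) and (21), this gives at $s=0$

$$|\mathcal D|\lesssim\varepsilon^{-2}e^{-nT},\qquad|dK\,\mathcal D|\lesssim e^{-nT},\qquad dH\,\mathcal D=-e^{-nT}\big[\operatorname{Re}\big(S(e^{in\varphi}-1)\big)+o(1)\big].$$

Recall that $Z,K,H$ scale as $\varepsilon,\varepsilon^2,\varepsilon^3$. By the mean value theorem, (12) says that $(\mathcal J+o(1))(P(\varphi)-P(0))$ equals minus the scaled difference $\mathcal D$. That difference is $O(\varepsilon^{-3}e^{-nT})$, and its $K$-component is smaller by a factor $\varepsilon$. The first two rows of (13) therefore give

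$$\mu(\varphi)-\mu(0)=\varepsilon^{-1}e^{-nT}\big[\operatorname{Re}\big(S(e^{in\varphi}-1)\big)+o(1)\big].$$

Our norm controls the analytic continuation to $|\operatorname{Im}\varphi|\le1$, so Cauchy's estimates bound the derivatives. This is (6), with $\mu_0=\mu_M+O(\varepsilon^N)$. Evaluating $\varepsilon$ and $k$ at $\mu_0$ instead of $\mu_M$ changes $T$ only by $o(1)$. This proves (i), and (iii) follows from (i), (ii) and the intermediate value theorem. ∎

## III. Opening of the pinning region

We turn to whether $S$ vanishes. The central case is a system (1) with $F_V\neq0$ whose nonlinear terms at the degenerate point are multiples of $u^5+\xi u^6$, and for which elimination of $v$ gives

$$(1+\partial_x^2)^2u=-(\beta-\alpha\partial_x^2)(u^5+\xi u^6),\qquad\alpha,\beta\ge0,\quad\alpha+\beta>0. \tag{22}$$

**Theorem 2.** *Consider an admissible degenerate point.*

*(a) If the system is odd and reduces there to (22) with $\xi=0$, then $S\ne0$ with $n=2$.*

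*(b) Suppose only that $G_V\le0$ there. Replace $F$ by $F-\eta u^5-\xi u^6$. The point remains admissible, and $S\ne0$ with $n=1$ for an open, dense, full-measure set of $(\eta,\xi)\in(0,\infty)\times\mathbb R$.*

The condition in (b) holds, after relabelling the species, whenever the homogeneous state is linearly stable without diffusion.

*Proof.* We first show that $S\neq0$ for (22) when $(\xi,n)=(0,2)$ or $(\xi,n)=(e^{-i\pi/4},1)$. Put $\xi_0=|\xi|$, and suppose that $S=0$.

### Return to the original variables

By (5), $q=5(\alpha+\beta)/2$. We scale $u$ so that $\alpha+\beta=6/5$, which makes $q=3$. The normal form has no terms of degree three or seven, so

$$u=2\sqrt\rho\cos\theta+O(\rho^{5/2}),\qquad\Omega(\rho,0)=1+\omega_2\rho^2+O(\rho^4),\qquad\chi_1=0.$$

The coefficient $\omega_2$ comes from the quintic term alone and is real. By (10), $\rho_0=(2z)^{-1}(1+O(z^{-2}))$.

Define $\psi^\pm(z,\theta)$ by integrating $dx/d\theta-1$ along the inner solutions from $\operatorname{Re}z=\pm\infty$. Then $\psi^\pm=\omega_2/(4z)+O(z^{-2})$. By (20), $(\partial_z+\partial_\theta)(\psi^--\psi^+)=O(\sigma e^{-n\sigma})$ on $z=-i\sigma$. Integrating mode by mode as in (17) gives $\psi^--\psi^+=O(\sigma^2e^{-n\sigma})$. The flow extends this bound and (20) to $|\operatorname{Re}z|\le1$.

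The near-identity coordinates $z+\psi^\pm$ and $\theta+\psi^\pm$ both advance at unit speed in $x$. Put $\zeta=i(z+\psi^\pm)$, $\vartheta=\theta+\psi^\pm$ and $u=e^{i\pi/4}W^\pm(\zeta,\vartheta)$. With $\partial=i\partial_\zeta+\partial_\vartheta$, equation (22) becomes

$$(1+\partial^2)^2W=(\beta-\alpha\partial^2)(W^5+\xi_0W^6). \tag{23}$$

For large $\operatorname{Re}\zeta$, $\pm\operatorname{Im}\zeta\ge-1/2$ and $|\operatorname{Im}\vartheta|\le1/2$, we have

$$W^\pm=\frac{1}{\sqrt{2\zeta}}\Big[\Big(1+\frac{\omega_2}{4\zeta}\Big)e^{i\vartheta}+\Big(1-\frac{\omega_2}{4\zeta}\Big)e^{-i\vartheta}\Big]+O(\zeta^{-5/2}). \tag{24}$$

The derivative of $u$ with respect to $Z$ is $O(|\zeta|^{1/2})$. Its derivatives with respect to $(z,\theta)$ are $O(|\zeta|^{-1/2})$. So on the common strip

$$|W^--W^+|\lesssim|\zeta|^{3/2}e^{-n\operatorname{Re}\zeta}. \tag{25}$$

### The Borel transform

Let $W$ equal $W^-$ below the real axis and $W^+$ above it. For $0<p<n$ define

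$$2\pi i\,\hat W(p)=\int_{\sigma-i\infty}^{\sigma+i\infty}e^{p\zeta}W\,d\zeta+\int_\sigma^\infty e^{p\zeta}(W^--W^+)\,d\zeta.$$

By Cauchy's theorem this is independent of large $\sigma$. From now on $\|\cdot\|$ is the unweighted $\ell^1$ norm of the Fourier coefficients $\hat W_l$. Taking $\sigma=1/p$ and using (24) gives, as $p\to0$,

$$\hat W=\frac{(1+\omega_2p/2)e^{i\vartheta}+(1-\omega_2p/2)e^{-i\vartheta}}{\sqrt{2\pi p}}+O(p^{3/2}). \tag{26}$$

Keeping $\sigma$ fixed and using (25) shows that $\hat W$ is continuous on $(0,n)$ and that, as $p\to n$,

$$\|\hat W(p)\|\lesssim(n-p)^{-5/2}. \tag{27}$$

To find the equation for $\hat W$, fix $p_1<n$ and add to $W$ the Cauchy integral

$$\frac{e^{-p_1\zeta}}{2\pi i\,\zeta^2}\int_\sigma^\infty\frac{\tau^2e^{p_1\tau}(W^--W^+)(\tau)}{\tau-\zeta}\,d\tau.$$

This removes the jump. It is $O(|\zeta|^{-2}e^{-p_1\operatorname{Re}\zeta})$ for $\operatorname{Re}\zeta\ge\sigma+1$, as are its derivatives, because the density is holomorphic and decays in a strip. The sum is holomorphic in a half-plane and, by (24), is a Laplace transform. Moving the inversion contour to the right shows that its inverse transform equals $\hat W$ for $p<p_1$.

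The sum also solves (23) up to an error of the same order, whose inverse transform vanishes for $p<p_1$. Since $p_1<n$ is arbitrary,

$$\hat W_l(p)=\Gamma(l-p)\big[\hat W^{*5}+\xi_0\hat W^{*6}\big]_l(p),\qquad \Gamma(\omega)=\frac{\beta+\alpha\omega^2}{(1-\omega^2)^2}\ge0, \tag{28}$$

on $(0,n)$, where $*$ is convolution in both $p$ and $l$. When $n=2$, only odd $l$ occur. In both cases the relevant factors $\Gamma(l-p)$ are therefore bounded, uniformly in $l$, on compact subsets of $(0,n)$.

### Positivity

Let $\Delta(p)=\sum_l\operatorname{dist}(\hat W_l(p),[0,\infty))$. Replacing each $\hat W_l$ by its nearest point in $[0,\infty)$ does not increase its modulus, and it makes the right side of (28) non-negative. Hence

$$\Delta\le\sup_l\Gamma(l-p)\;\big(5\|\hat W\|^{*4}+6\xi_0\|\hat W\|^{*5}\big)*\Delta. \tag{29}$$

As $p\to0$, (26) gives $\Delta=O(p^{3/2})$ and $\|\hat W\|^{*4}\sim4p$, while $\sup_l\Gamma(l-p)\sim3/(10p^2)$. So (29) reads

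$$\Delta(p)\le\frac{6+o(1)}{p^2}\int_0^p(p-p')\Delta(p')\,dp'.$$

This operator multiplies $p^{3/2}$ by $24/35+o(1)<1$. Thus $\Delta=0$ near zero, and Gronwall's inequality applied to (29) extends this to $(0,n)$. Every $\hat W_l$ is therefore non-negative.

If $\hat W_{\pm1}>0$ almost everywhere on $(0,p_0)$, then (28) gives the same on $(0,\min(5p_0,n))$. By (26) and induction, this holds on all of $(0,n)$. When $n=1$, the sixth-order term then makes $\hat W_2$ positive too. In both cases

$$\Lambda(t)=\hat W_{n-1}(n-t)+\hat W_{n+1}(n-t)$$

is positive for almost every small $t>0$.

Fix a small $t_0$ and put $I(t)=\int_t^{t_0}(t'-t)\Lambda(t')\,dt'$. In (28) with $l=n\pm1$, keep only the quintic terms in which one factor is $\hat W_{n\pm1}$ with argument above $n-t_0$, and the other four are $\hat W_{\pm1}$.

The distinguished factor has five possible positions. The other four preserve its index in six ways and exchange $n-1$ with $n+1$ in four ways. By (26), each such fourfold convolution is asymptotic to $(t'-t)/4$. Since $\Gamma(\pm1+t)\sim3/(10t^2)$,

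$$t^2I''=t^2\Lambda\ge\Big(\frac3{10}\cdot5\cdot10\cdot\frac14-o(1)\Big)I\ge2I$$

on $(0,t_0)$, provided $t_0$ is small enough.

So $t^2I'-2tI$ is non-decreasing. It vanishes at $t_0$, and by (27) it tends to zero as $t\to0$. It therefore vanishes identically. As $I'\le0\le I$, this forces $I\equiv0$, contradicting the positivity of $\Lambda$. Hence $S\ne0$ in both cases, which proves (a).

### Generic kinetics

For (b), the added terms do not affect the normal form below degree five. Put $\lambda=\eta^{-1/4}$ and $\xi'=\lambda^5\xi$, and rescale $(u,v)$ by $\lambda$. If $\mathbf n$ denotes the original nonlinear terms, the new ones are

$$\lambda^{-1}\mathbf n(\lambda u,\lambda v)-(u^5+\xi'u^6,\,0).$$

They are analytic at $\lambda=0$. A double Turing root with $G_V\le0$ requires $F_V\ne0$. At $\lambda=0$, elimination of $v$ gives

$$D_1D_2(1+\partial_x^2)^2u=-(|G_V|-D_2\partial_x^2)(u^5+\xi'u^6),$$

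which has the form (22).

Before normalisation, the quintic coefficient of this family is $\lambda^4q+q_0$ with $q_0>0$, so the point is admissible. The normalised value of $q_K$ is proportional to $\lambda^2/\sqrt{\lambda^4q+q_0}$. This is bounded, so one $N$ serves for all $\lambda$.

By (19), $S(\lambda,\xi')$ is analytic in $\lambda\in[0,\infty)$ and entire in $\xi'$. We have shown it to be non-zero at $\lambda=0$ for a complex value of $\xi'$. It therefore cannot vanish identically for real $\lambda>0$ and real $\xi'$. Its real zero set is closed, nowhere dense and of measure zero. ∎

Part (a) covers the steady states of the Swift–Hohenberg equation

$$u_t=b_1u-(1+\partial_x^2)^2u+b_3u^3-u^5,$$

on setting $v=u+u_{xx}$. Here $\varepsilon=\sqrt{27/640}\,b_3+O(b_3^2)$. Snaking thus occurs for every small $b_3>0$, in an interval about $b_1\approx-27b_3^2/160$. Its length is asymptotic to a positive multiple of $b_3^{-1}\exp[-8\sqrt{30}\,\pi/(9b_3)]$, which confirms the exponential rate predicted in Ref. [6].

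## IV. Illustration for systems with source and loss

### A quintic exchange law

Let $u=U-b/r$ and $\Pi(u)=\pi_0+\pi_1u+\pi_3u^3-u^5$, and consider

$$U_t=D_1U_{xx}+\Pi(u)+hV-rU,\qquad V_t=D_2V_{xx}-\Pi(u)-hV+b,$$

with $b,r,h>0$. Mass is conserved apart from the source $b$ and the loss $rU$. The system is odd about its homogeneous state, and steady states satisfy

$$D_1u''''+(\pi_1-r-hD_1/D_2)u''+(hr/D_2)u=(u^5-\pi_3u^3)''.$$

There is an admissible degenerate point at $\pi_3=0$ and $\pi_1=r+hD_1/D_2+2\sqrt{hrD_1/D_2}$. There the equation reduces to (22) with $\beta=\xi=0$. By Theorems 1 and 2(a), snaking occurs for all small $\pi_3>0$, whatever the source rate, loss rate and diffusivities.

### The generalised Schnakenberg system

The model of Ref. [4] is

$$\begin{aligned}U_t&=D_1U_{xx}+k_2U^2V-(c+r)U+hV,\\ V_t&=D_2V_{xx}-k_2U^2V+cU-hV+b.\end{aligned} \tag{30}$$

Its homogeneous state is $U_0=b/r$, $V_0=(c+r)U_0/(k_2U_0^2+h)$. Put

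$$a=\frac{k_2U_0^2}{k_2U_0^2+h},\qquad\delta=\frac{D_1U_0}{D_2V_0},\qquad R=\frac r{c+r},\qquad j=\sqrt{\delta R}.$$

The map $(k_2,D_1)\mapsto(a,\delta)$ is a diffeomorphism from the positive quadrant onto $(0,1)\times(0,\infty)$. We now use relative deviations $U=U_0(1+u)$ and $V=V_0(1+v)$, with length unit $\sqrt{D_1/(c+r)}$. Steady states obey

$$u''+(2a-1)u+v+\mathcal N=0,\qquad\delta u''+v''=j^2u,\qquad\mathcal N=a(u^2+2uv+u^2v).$$

The Turing curve is $2a-1=\delta+2j$, with $k_c^2=j$. Along it define

$$g=j+j^2/R,\qquad e=1-2g,\qquad m=ae,$$

so that $2a=1+g+j$, $\tfrac12<a<1$ and $0<j<g$.

**Theorem 3.** *For all positive $b,c,r,h,D_2$, the Turing bifurcation of (30) is subcritical where*

$$\Sigma=\frac{4e^2}j-15e-\frac{27g}{2a}$$

*is positive, and supercritical where it is negative. The Turing curve in the $(k_2,D_1)$ plane contains one or two zeros of $\Sigma$. Each is an admissible degenerate point.*

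*Proof.* Rescale $x$ so that $k_c=1$, and put $w=v+gu$. On the Turing curve,

$$w''+w=-\mathcal N,\qquad j(u''+u)=w'',\qquad\mathcal N=a\,[eu^2-gu^3+(2u+u^2)w].$$

At frequency $\omega$ this means $w=\mathcal N/(\omega^2-1)$ and $u=\omega^2\mathcal N/[j(\omega^2-1)^2]$.

Let $\mathcal A$ be the first harmonic of $u$. Then that of $w$ is $-2ij\mathcal A'$ to leading order, and the mean of $u$ has weight six. Put $u_2=4m/(9j)$. Up to weight four, the terms quadratic in $\mathcal A$ are

$$\begin{aligned}\text{second harmonic of }u:&\quad u_2\mathcal A^2-i\big(\tfrac{16}9a-\tfrac{10}3u_2\big)\mathcal A\mathcal A',\\ \text{second harmonic of }w:&\quad\tfrac13m\mathcal A^2-i\big(\tfrac43aj-\tfrac89m\big)\mathcal A\mathcal A',\\ \text{mean of }w:&\quad-2m|\mathcal A|^2+4iaj(\bar{\mathcal A}\mathcal A'-\mathcal A\bar{\mathcal A}').\end{aligned}$$

The first harmonic of $\mathcal N$ equals $-4j\mathcal A''$. Its part of weight three is

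$$a\big(2eu_2-3g-\tfrac{10}3m\big)|\mathcal A|^2\mathcal A=\tfrac29a^2\Sigma\,|\mathcal A|^2\mathcal A,$$

which gives the criticality condition.

*Zeros of $\Sigma$.* We have $\Sigma\to+\infty$ as $j\to0$, and $\Sigma<0$ at $e=0$, where still $a<1$. At any zero with $e>0$, both factors of $e(4e/j-15)$ are positive and decrease with $j$, while $g/(2a)$ increases. So $d\Sigma/dj<0$ there, and there is exactly one such zero.

For $e<0$, regard $\Sigma$ as a function of $g$. The term $4e^2/j$ increases, because $|e|$ and $|e|/j$ do. The term $-15e$ has derivative $30$, and $27g/(2a)$ has derivative below $27$. There is thus at most one further zero, and it is simple.

Since $\mu=(\delta+2j+1-2a)/(4j)$ varies transversally to the Turing curve, $(\mu,\nu)$ are coordinates at each zero. It remains to show that $q>0$.

*The quintic coefficient.* Where $\Sigma=0$, so that $2eu_2=3g+10m/3$, the amplitude equation is

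$$-4j\mathcal A''=a\big[-i\beta_1|\mathcal A|^2\mathcal A'-i\beta_2\mathcal A^2\bar{\mathcal A}'+\beta_3|\mathcal A|^4\mathcal A\big].$$

The terms listed above give

$$\beta_1=-10g-\tfrac{28}3m-\tfrac{16}3aj+4j,\qquad\beta_2=8aj-\tfrac{16}9m-2j.$$

For $\beta_3$ we take $\mathcal A$ constant. The third harmonics of $u$ and $w$ have coefficients

$$u_3=\frac{9a(g+2m)}{32j},\qquad w_3=\frac{a(g+2m)}4.$$

At fourth order, the mean and second harmonic of $\mathcal N/a$ have coefficients

$$n_0=\big(\tfrac{14}3m-3g\big)u_2-\tfrac{10}3m,\qquad n_2=2eu_3-(6g+4m)u_2+2w_3-\tfrac43m.$$

At fifth order we obtain

$$\begin{aligned}\beta_3&=\big(2u_2+\tfrac23a\big)n_2-2an_0+4mu_3-6gu_2^2+(2u_2+1)w_3-\tfrac83mu_2\\ &=-\tfrac1{32}(495g+94m)u_2^2+\big(\tfrac{55}8ag-\tfrac94am-\tfrac{16}3m\big)u_2+a(g+2m)\big(\tfrac a3+\tfrac14\big)+\tfrac{52}9am.\end{aligned}$$

By (5), $\Psi=16j^2q/a^2$ equals $-4j\beta_3/a-(\beta_1+\beta_2)(3\beta_1-5\beta_2)/16$. Substituting $ju_2=4m/9$ and $ju_2^2=2a(9g+10m)/27$ gives

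$$\begin{aligned}\Psi={}&\frac{45}2g^2+\frac{26}3gm+\Big(\frac{256}{27a}-\frac{46}{81}\Big)m^2\\&-j\Big[\Big(\frac{94a}3-\frac{33}2\Big)g+\Big(\frac{1036a}{27}+\frac{67}9\Big)m\Big]+\frac{(4a+3)(28a-11)}{12}j^2.\end{aligned}$$

The last term is positive. If $m<0$, then $a<1$ and $j<g$ give

$$\Psi>\tfrac{23}3g^2+\tfrac{26}3gm+8m^2,$$

and this quadratic form is positive definite.

If $m>0$, then $\Sigma=0$ implies $j<4e/15=4m/(15a)$. Hence $a<(19+7g)/30<3/4$. Since $376/45<26/3$, it also follows that

$$\Psi>\frac{45}2g^2+\Big(\frac{1012}{135a}-\frac{54}5\Big)m^2.$$

For $g\le1/5$ we have $a<17/25$, and the bracket is positive. For $g>1/5$ the bracket exceeds $-1$, while $m^2<9/25<45g^2/2$. Thus $q>0$ in every case. ∎

The system (30) therefore always has the two unbounded branches of Theorem 1 near some point of the $(k_2,D_1)$ plane, and its pinning region obeys (6). Since $G_V<0$, Theorem 2(b) applies as well. Adding $\eta(U-U_0)^5+\xi(U-U_0)^6$ to the loss term gives $S\ne0$ for almost every $\eta>0$ and $\xi$, however small.

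## V. Conclusions

The scenario proposed in Ref. [4] holds rigorously for analytic two-component systems on the line. Every admissible degenerate Turing point produces localised patterns with arbitrarily many peaks, and the width formula previously known from formal asymptotics is valid. For generic kinetics the branches fold infinitely often, and infinitely many patterns coexist over an open parameter interval. For the quintic exchange model and the cubic–quintic Swift–Hohenberg equation, no genericity assumption is needed.

We have not proved that $S\ne0$ for the unmodified Schnakenberg kinetics. For that model, Theorem 1(i) and (ii) are unconditional, but (iii) still depends on the constant (19). Our results concern steady states near the degenerate point. Their temporal stability, and their counterparts in two dimensions, are not addressed here.
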